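# Small associatives between nearby coassociatives are counted by the Seiberg–Witten invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Leung and Wang conjectured that the associative 3-folds of small volume with boundary on two nearby coassociative 4-folds are counted by the Seiberg–Witten invariant. We prove this for disjoint coassociatives and generic closed $G_2$-structures. The count runs over all associative integral currents of small mass in a given class, with no assumption on their regularity, topology or multiplicity. The main steps are a compactness theorem and an $\varepsilon$-regularity and uniqueness theorem. Both hold for every closed $G_2$-structure, in particular for torsion-free ones.

## 1. Introduction

Let $(M,\varphi)$ be a 7-manifold with a closed $G_2$-structure, metric $g$, and cross product given by $g(a\times b,c)=\varphi(a,b,c)$. Let $C_t$, for $t$ near $0$, be a smooth family of closed connected embedded coassociative submanifolds, with normal velocity $v$ along $C=C_0$. The form $\omega=\iota_v\varphi|_C$ is closed and self-dual [Mc].

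Except in Theorem 5, we assume that $v$ is nowhere zero. Then $C_0\cap C_t=\emptyset$ for small $t>0$, the form $\omega$ is symplectic, and $J=|v|^{-1}v\times$ is a compatible almost complex structure.

Leung and Wang [LW] conjectured that the number of associatives of small volume with boundary on $C_0\cup C_t$ is given by the Seiberg–Witten invariants of $C$. This is a $G_2$ analogue of the theorem of Fukaya and Oh [FO]. They also asked for an $\varepsilon$-regularity theorem showing that every such associative comes from a $J$-holomorphic curve.

### Previous results

Gayet and Witt [GW] proved that the boundary value problem is elliptic and computed its index. The strongest result on the conjecture is due to Leung, Wang and Zhu [LWZ], who also work in the disjoint case. They construct a family of thin associatives from each regular smooth $J$-holomorphic curve. In the other direction, [LW] and [LWZ] show that the limit of a family is holomorphic *assuming* that the boundaries converge in $C^1$.

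These results do not give compactness, uniqueness or finiteness, and they do not treat multiple covers or signs. A compactness theorem for a different degeneration, in which associatives collapse to one-dimensional cycles in a K3 fibration, was recently proved by Y. Li [Li]. For the difficulties in counting associatives in general, see [Jo].

### Definitions

Fix a compact neighbourhood of $C$; if $M$ is closed, take $M$ itself. An **instanton** at time $t>0$ is an integral 3-current $A$ supported in this neighbourhood, calibrated by $\varphi$, with $\operatorname{spt}\partial A\subset C_0\cup C_t$. Write $\partial A=\partial^+A-\partial^-A$, with $\partial^-A$ in $C_0$ and $\partial^+A$ in $C_t$. The **class** of $A$ is $[A]=[\partial^-A]\in H_2(C;\mathbb Z)$. We call $A$ **small** if its mass satisfies $\mathbf M(A)\le\varepsilon_0$. The constant $\varepsilon_0>0$ is fixed in Lemma 3.2 and does not depend on $t$.

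A **$J$-cycle** is a finite, possibly empty, sum $\sum m_i\Sigma_i$ of distinct closed irreducible $J$-holomorphic curves with positive integer multiplicities. We measure its area with the metric $\omega(\cdot,J\cdot)$.

A connected embedded $J$-holomorphic curve $\Sigma$ has a normal bundle $N$ and a real-linear normal Cauchy–Riemann operator $L$. We call $\Sigma$ **$m$-rigid** if $L$ is bijective and $f^*L$ is injective for every connected holomorphic branched cover $f:\Sigma'\to\Sigma$ of degree at most $m$.

For the count, fix $\alpha\in H_2(C;\mathbb Z)$ satisfying Taubes' condition

$$\alpha\cdot[S]\ge-1\quad\text{for every embedded symplectic sphere $S$ of square $-1$.}\tag{1.1}$$

This condition is vacuous when $C$ is minimal. Put $d=\frac12(\alpha\cdot\alpha+c_1(\alpha))$ and fix a set $\mathbf p\subset C$ of $\max(d,0)$ points. We call $J$ **$\alpha$-regular** if there are finitely many $J$-cycles of class $\alpha$ through $\mathbf p$, and each has the following properties.

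* Its components are embedded and pairwise disjoint.
* For each component $\Sigma$, the operator $L$ is onto and the evaluation map $\ker L\to\bigoplus_{p\in\mathbf p\cap\Sigma}N_p$ is bijective.
* Each component of multiplicity $m>1$ is an $m$-rigid torus with trivial normal bundle.

This is the generic situation in which Taubes defines his Gromov invariant.

Let $SW(\alpha)\in\mathbb Z$ be the Seiberg–Witten invariant of the canonical spin$^c$ structure twisted by the Poincaré dual of $\alpha$. We use the homology orientation determined by $\omega$ and, if $b^+(C)=1$, the chamber determined by $\omega$.

### Results

**Theorem 1 (the count).** *Suppose that $J$ is $\alpha$-regular. For all sufficiently small $t>0$, the set $\mathcal M_t(\alpha)$ of small instantons of class $\alpha$ whose support contains $\mathbf p$ is finite. It is in bijection with the set of $J$-cycles of class $\alpha$ through $\mathbf p$. The instanton corresponding to $\sum m_i\Sigma_i$ is $\sum m_iY_i$, where the $Y_i\cong[0,1]\times\Sigma_i$ are disjoint smooth embedded associatives. Moreover,*

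$$\sum_{A\in\mathcal M_t(\alpha)}\operatorname{wt}(A)=SW(\alpha).$$

The integer $\operatorname{wt}(A)$ is defined in Section 7 from the deformation operators of the $Y_i$. It is $\pm1$ when all the $m_i$ equal $1$.

The next two theorems need no genericity.

**Theorem 2 (compactness).** *As $t\to0$, we have $\mathbf M(A)=(1+o(1))\,t\,\omega([A])$, uniformly over all small instantons.*

*Let $A_j$ be small instantons at times $t_j\to0$, with $\omega([A_j])$ bounded. After passing to a subsequence, there is a $J$-cycle $S$ with $[S]=[A_j]$ such that:*

1. *$\partial^-A_j\to S$ in the flat norm;*
2. *the measures $t_j^{-1}\|A_j\|$ converge to the area measure of $S$;*
3. *$\operatorname{spt}A_j\to\operatorname{spt}S$ in the Hausdorff sense. In particular, $A_j=0$ for large $j$ if $S=0$.*

In this situation we say that $A_j$ **converges** to $S$.

**Theorem 3 (regularity and uniqueness).** *Let $\Sigma$ be a connected embedded $J$-holomorphic curve, possibly obstructed. Let $\kappa_0:\mathcal B\to\operatorname{coker}L$ be its Kuranishi map, defined on a small ball $\mathcal B\subset\ker L$. For small $t>0$ there are smooth maps $\kappa_t:\mathcal B\to\operatorname{coker}L$, with $\kappa_t=\kappa_0+O(t)$ in every $C^k$, and smooth submanifolds $Y_{t,a}\cong[0,1]\times\Sigma$, for $a\in\mathcal B$, with boundary on $C_0\cup C_t$. The submanifold $Y_{t,a}$ is associative exactly when $\kappa_t(a)=0$.*

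*If instantons $A_j$ converge to $m\Sigma$, then the following hold for large $j$.*

1. *If $m=1$, then $A_j=Y_{t_j,a_j}$, where $a_j\to0$ and $\kappa_{t_j}(a_j)=0$.*
2. *If $\Sigma$ is $m$-rigid, then $A_j=mY_{t_j,0}$.*

The hypothesis of Theorem 1 is generic, and it can be met in the torsion-free setting.

**Theorem 4.**

1. *Among the closed $G_2$-structures cohomologous to $\varphi$ for which the $C_t$ with $t$ small are coassociative, those inducing an $\alpha$-regular $J$ are open and dense.*
2. *Let $C$ be a closed symplectic 4-manifold with $b^+>1$ and $\Lambda^+$ trivial, and fix finitely many classes satisfying (1.1). Then $C$ lies in a family of coassociatives in a noncompact torsion-free $G_2$-manifold to which Theorem 1 applies for all these classes.*

For example, let $C$ be obtained from a K3 surface by knot surgery along an elliptic fibre $F$, using a fibred knot of genus $\gamma$. It is symplectic and homeomorphic to K3, so $\Lambda^+$ is trivial. By Theorems 1 and 4 and [FS], the counts of associatives in the classes $0,F,\dots,2\gamma F$ are the coefficients of the Alexander polynomial, normalised to have constant term $1$. So counts of associatives in torsion-free $G_2$-manifolds distinguish infinitely many smooth structures on the coassociative.

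When the coassociatives intersect, we prove compactness away from the zeros of $v$.

**Theorem 5.** *Allow $v$ to vanish, and let $Z$ be its zero set. Let $A_j$ be instantons at times $t_j\to0$ with $\mathbf M(A_j)\le\Lambda t_j$. A subsequence of the measures $t_j^{-1}\|A_j\|$ converges on $M\setminus Z$ to the area measure of a locally integral cycle in $C\setminus Z$. This cycle is calibrated by $\omega$ and has area at most $\Lambda$.*

**What is not proved.** We do not prove the counting formula when $Z\ne\emptyset$; see [T3, Ge] for the four-dimensional side of that case. On a given compact torsion-free $G_2$-manifold, $\alpha$-regularity remains a hypothesis, because the perturbation in Theorem 4(1) need not be torsion-free. The threshold for $t$ in Theorem 1 depends on $\alpha$ and $\mathbf p$.

**Method.** A maximum principle confines small instantons to a thin slab, where they satisfy a two-dimensional monotonicity formula at scales above $t$. A similar drop in dimension appears in [Li]. To prove Theorem 3, we compare an arbitrary current with a smooth solution, magnify their difference, and slice. The limit is a holomorphic cycle in $N$, which must be supported on the zero section.

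This combines the height and tilt estimates of De Giorgi and Allard with the normal rescaling used to isolate rigid holomorphic curves [T1, We, DW]. The linear theory rests on an energy identity from [LW, §4.3].

Throughout, $K$ and $c$ denote positive constants independent of $t$ and of the instanton. They may change from line to line.

## 2. Quoted results

We use the standard slicing, compactness, constancy and interior monotonicity theorems of geometric measure theory [Si]. We also use the following two results.

**(Q1)** ([RT]; [DW, Proposition 4.4].) Let $T$ be a compactly supported integral 2-cycle in an almost Hermitian manifold with Hermitian form $\hat\omega$. If $\mathbf M(T)=T(\hat\omega)$, then $T$ is a holomorphic cycle.

For the second we recall Taubes' weights [T1]; see also [IP, §2]. Suppose that $J$ is $\alpha$-regular, and let $\Sigma$ be a component of one of the cycles. The straight path from $L$ to its complex-linear part orients $\det L$, and hence $\ker L$. Let $\epsilon=\pm1$ be the sign of the evaluation isomorphism. If $\ker L=0$, this is the mod 2 spectral flow of the path. Set $\operatorname{wt}(\Sigma,1)=\epsilon$.

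For a torus of multiplicity $m>1$, twist $L$ by each of the three nontrivial flat real line bundles. The twisted operators are invertible, and so have signs. Let $k$ be the number of negative signs. Then $\operatorname{wt}(\Sigma,m)$ is the coefficient of $x^m$ in $P_k(x)^\epsilon$, where

$$P_0=\frac1{1-x},\quad P_1=1+x,\quad P_2=\frac{1+x}{1+x^2},\quad P_3=\frac{(1+x)(1-x^2)}{1+x^2}.\tag{2.1}$$

The weight of a cycle is the product of the weights of its components.

**(Q2)** (Taubes [T1, T2].) Assume (1.1). Then $\alpha$-regularity holds for a dense set of $\omega$-compatible $J$, and it is an open condition on $(\omega,J)$. For $\alpha$-regular $J$, the weights of the $J$-cycles of class $\alpha$ through $\mathbf p$ sum to $SW(\alpha)$.

In this formulation, openness and local constancy of the sum are the usual consequences of Gromov compactness, the implicit function theorem, and the isolation of rigid curves [We, Appendix B].

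Taubes phrases rigidity of tori using only unbranched covers, which is equivalent. Indeed, a kernel element on a branched cover defines a closed holomorphic curve in the total space of $N$, for the structure $\hat J$ of Section 6 with $\beta=0$. By adjunction its underlying simple curve is a torus, and so is unbranched over $\Sigma$.

## 3. A priori estimates

Parametrise the $C_s$ by embeddings of $C$ whose velocity is normal to $C_s$. For small $s$ they sweep out an embedded 5-manifold $W$. Identify the normal bundle of $W$ isometrically with the pullback of a rank two bundle $E\to C$.

The normal exponential map gives coordinates $(x,s,w)$, with $w\in E_x$, on a neighbourhood $\mathcal U$ of $C$. Write $\pi(x,s,w)=x$. Then $C_\tau=\{s=\tau,\ w=0\}$, and along $C_\tau$ we have

$$(TC_\tau)^\perp=\ker d\pi=\mathbb R\partial_s\oplus E.\tag{3.1}$$

Choose a metric connection on $E$, and let $Dw$ be the covariant derivative of the tautological section $w$. Its kernel along $W$ is $TW$. Put $n=v/|v|$. We identify oriented planes with unit simple multivectors.

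The cross product of two vectors tangent to a coassociative is normal to it. This has two consequences at a point $x\in C$.

**(L1)** No associative plane lies in $T_xC$.

**(L2)** Every associative plane $P\subset T_xW$ has the form $n\wedge e\wedge Je$, for a unit vector $e\in T_xC$.

For (L2), note that $P\cap T_xC$ is a 2-plane. If $e,e'$ is an orthonormal basis of it, then $e\times e'$ lies in $P$ and is normal to $C$. So $e\times e'=\pm n$, and $e'=\pm Je$.

Let $A$ be an instanton and put $\mu=\|A\|$. Under an integral sign, $P$ denotes the tangent plane of $A$. Put $\Delta_Pf=\operatorname{tr}_P\operatorname{Hess}f$. An inequality for $\Delta f$ means that inequality for $\Delta_Pf$, for all associative planes $P$ at the points of $\operatorname{spt}A$ under consideration.

Call $f$ **Neumann** if $\nabla f$ is tangent to $C_0\cup C_t$ along $C_0\cup C_t$. By (3.1), functions pulled back by $\pi$ are Neumann. So is $|w|^2$.

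**Lemma 3.1.**

(a) *If a smooth vector field $X$ is tangent to $C_0$ and $C_t$, then $\int\operatorname{div}_PX\,d\mu=0$.*

(b) *(Maximum principle.) Let $F$ be a smooth Neumann function on an open set $O$, with $\Delta F>0$. If $\{y\in O\cap\operatorname{spt}A:F(y)\ge\lambda\}$ is compact, then $F\le\lambda$ on $O\cap\operatorname{spt}A$.*

*Proof.* (a) Move $P$ by the flow of $X$. The calibration inequality holds at all times and is an equality at time zero. Differentiating gives $\operatorname{div}_PX=(\mathcal L_X\varphi)(P)$. Hence the integral equals $A(d\iota_X\varphi)=\partial A(\iota_X\varphi)$. This vanishes because $X$ and the rectifiable current $\partial A$ are tangent to the coassociatives.

(b) Take a smooth function $\chi$ that vanishes on $(-\infty,\lambda]$ and is positive and increasing on $(\lambda,\infty)$. Let $X=\chi(F)\nabla F$, cut off outside a neighbourhood of the given compact set. On $\operatorname{spt}A$ we have $\operatorname{div}_PX\ge\chi(F)\Delta_PF$. By (a), $\mu\{F>\lambda\}=0$. ∎

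**Lemma 3.2 (confinement).** *There is $\varepsilon_0>0$ such that, for small $t$, every instanton of mass at most $\varepsilon_0$ is supported in*

$$\{0\le s\le t,\ \ |w|\le Ks(t-s)\}\subset\mathcal U$$

*and satisfies*

$$\int\big|Dw|_P\big|^2\,d\mu\le Kt^2\,\mathbf M(A).$$

*Proof.* Along $C$, the Hessian of $s^2+|w|^2$ is nonnegative with kernel $TC$. By (L1), after shrinking $\mathcal U$, the function

$$\rho=s(s-t)+|w|^2$$

satisfies $\Delta\rho\ge c$ on $\mathcal U$ for all small $t$. The same holds for $s^2+|w|^2$ and $(s-t)^2+|w|^2$.

A point of $\operatorname{spt}A\setminus\mathcal U$ is the centre of a ball of fixed radius that misses $C_0\cup C_t$. Interior monotonicity then gives a fixed positive lower bound for $\mathbf M(A)$. Choose $\varepsilon_0$ below this bound, so that $\operatorname{spt}A\subset\mathcal U$.

The maximum principle on $\{\rho>0\}$ gives $\rho\le0$ on $\operatorname{spt}A$. In particular, $0\le s\le t$ there.

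Where $w\neq0$ we have $\operatorname{Hess}|w|\ge-Kg$, since $|w|$ is locally a convex Lipschitz function of smooth coordinates. For large $K_1$, the function $F=|w|+K_1\rho$ therefore has $\Delta F>0$ on $O=\{w\ne0\}$. For $\lambda>0$, the condition $F\ge\lambda$ forces $|w|\ge\lambda$ on $\operatorname{spt}A$. So the maximum principle applies and gives $F\le0$, which proves the bound on $|w|$.

Finally, $\Delta_P(\frac12|w|^2)\ge\big|Dw|_P\big|^2-K|w|$. Integrate this using Lemma 3.1(a). ∎

The next lemma turns integral bounds into pointwise bounds, up to the boundary.

**Lemma 3.3.** *Let $A_j$ be instantons at times $t_j\to0$ with $\mathbf M(A_j)\le\Lambda t_j$. Let $f_j$ be smooth Neumann functions defined near $\operatorname{spt}A_j$, with $0\le f_j\le1$ and $\Delta f_j\ge-\Lambda$ on $\operatorname{spt}A_j$. If $\int f_j\,d\mu_j=o(t_j)$, then $\max_{\operatorname{spt}A_j}f_j\to0$.*

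*Proof.* Drop the index $j$. Constants may depend on $\Lambda$, and a maximum over the empty set is $0$.

First let $y\in\operatorname{spt}A$ have $s(y)=t/2$. Using the distance of $g|_C$, put

$$r^2=\operatorname{dist}_C(\pi(\cdot),\pi(y))^2+|w|^2,\qquad h=\tfrac12r^2.$$

The function $h$ is Neumann. At $\pi(y)$ its Hessian is the orthogonal projection onto $n^\perp$, whose trace on any 3-plane is at least $2$. For $R\ge t$, the set $\operatorname{spt}A\cap\{r\le R\}$ lies within distance $KR$ of $\pi(y)$. So there is a fixed $R_0>0$ such that on this set, for $t\le R\le R_0$,

$$\Delta h\ge2-KR\ge1,\qquad|\nabla h|^2\le(1+KR)\,2h.\tag{3.2}$$

In particular, $\tilde f=f+\Lambda h$ is nonnegative and $\Delta\tilde f\ge0$.

Fix a smooth convex nonincreasing function $\psi$ with $\psi'=-1$ on $[0,\frac18]$ and $\psi=0$ on $[\frac12,\infty)$. Put

$$\chi=R^2\psi(h/R^2),\qquad I(R)=-\int\tilde f\,\psi'(h/R^2)\,d\mu.$$

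Lemma 3.1(a), applied to $\tilde f\nabla\chi-\chi\nabla\tilde f$, gives $\int\tilde f\,\Delta_P\chi\,d\mu\ge0$. By (3.2), this implies

$$(1+KR)\,RI'(R)\ge(2-KR)\,I(R).$$

Thus $e^{KR}R^{-2}I(R)$ is nondecreasing on $[t,R_0]$, after enlarging $K$. The same argument with $\tilde f=1$ gives $\mu\{r\le R\}\le KtR^2$ for $t\le R\le R_0/2$.

The ball $B(y,ct)$ misses $C_0\cup C_t$ and lies in $\{r\le t/2\}$. In this ball $A$ is stationary, and its density at $y$ is at least one. The interior mean value inequality [Si, §17] gives $\tilde f(y)\le Kt^{-3}I(t)$. Therefore

$$f(y)\le\frac{K\,I(R)}{tR^2}\le\frac K{tR^2}\int f\,d\mu+KR^2.$$

Let $j\to\infty$ and then $R\to0$. This shows that the maximum of $f$ on $\operatorname{spt}A\cap\{s=t/2\}$ tends to zero.

Now apply the maximum principle to $f+K(s^2+|w|^2)$ on $\{s<t/2\}$, and to $f+K((s-t)^2+|w|^2)$ on $\{s>t/2\}$. It shows that the maximum of $f$ on $\operatorname{spt}A$ exceeds its maximum on the middle slice by at most $Kt^2$. ∎

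## 4. Proof of Theorem 2

For almost every $\tau\in(0,t)$, the projected slice $S_\tau=\pi_\#\langle A,s,\tau\rangle$ is an integral cycle in $C$, and

$$S_\tau-\partial^-A=\partial\,\pi_\#(A\llcorner\{s<\tau\}).\tag{4.1}$$

So these cycles all have class $[A]$ and lie within flat distance $K\mathbf M(A)$ of $\partial^-A$.

Measure bivectors and masses on $C$ with the metric $\omega(\cdot,J\cdot)=|v|g$. Put $q=\pi_*(P\llcorner ds)$. For every 2-form $\gamma$ on $C$, slicing gives

$$\int_0^tS_\tau(\gamma)\,d\tau=\int\gamma(q)\,d\mu,\qquad\int_0^t\mathbf M(S_\tau)\,d\tau\le\int|q|\,d\mu.\tag{4.2}$$

For the planes in (L2) we have $q=|v|^{-1}e\wedge Je$, so $|q|=\omega(q)=1$. These are exactly the associative planes over $C$ on which $Dw$ vanishes. Lemma 3.2, Chebyshev's inequality and compactness of the Grassmann bundle now give

$$\int\Big(\big||q|-1\big|+|\omega(q)-1|\Big)\,d\mu=o(1)\,\mathbf M(A),\tag{4.3}$$

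uniformly as $t\to0$. Taking $\gamma=\omega$ in (4.2) proves the mass formula.

Now consider the sequence $A_j$. The mass formula gives $\mathbf M(A_j)=O(t_j)$. The quantity $\mathbf M(S_\tau)-S_\tau(\omega)$ is nonnegative by Wirtinger's inequality. By (4.2) and (4.3), its average over $\tau$ tends to zero. Choose slices $S_{\tau_j}$ along which it tends to zero.

These slices have bounded mass, so a subsequence converges to an integral cycle $S$ with $\mathbf M(S)=S(\omega)$. By (Q1), $S$ is a $J$-cycle. Flat convergence of integral cycles gives $[S_{\tau_j}]=[S]$ for large $j$. Assertion 1 follows from (4.1).

For $f\in C^\infty(C)$, equations (4.1)–(4.3) give $t_j^{-1}\int\pi^*f\,d\mu_j\to S(f\omega)$. Together with Lemma 3.2, this proves assertion 2. It also shows that each point of $\operatorname{spt}S$ is a limit of points of $\operatorname{spt}A_j$.

Conversely, choose a smooth $f:C\to[0,1]$ that vanishes on $\operatorname{spt}S$ and equals $1$ outside a given neighbourhood of it. Lemma 3.3, applied to $\pi^*f$, shows that $\pi(\operatorname{spt}A_j)$ eventually lies in that neighbourhood. This proves assertion 3. ∎

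## 5. The smooth solutions

Fix a connected embedded $J$-holomorphic curve $\Sigma$. Use the exponential map to identify a neighbourhood of $\Sigma$ in $C$ with a disc bundle in $N$. Over it, identify $E$ isometrically with the pullback of $E|_\Sigma$. This gives coordinates

$$(z,s,\xi),\qquad z\in\Sigma,\quad\xi=(u,w)\in\nu_z:=N_z\oplus E_z,$$

near $\Sigma$ in $M$. Fix metric connections on $N$ and $E|_\Sigma$. For sections of these bundles, $\nabla$ denotes differentiation along $\Sigma$. Superscripts $N$ and $E$ denote components.

### 5.1 The equation

**Lemma 5.1.** *A $C^1$-small graph $\xi(z,s)$, with $s$ small and oriented by $ds\wedge\mathrm{vol}_\Sigma$, is associative if and only if*

$$\partial_s\xi=G(z,s,\xi,\nabla\xi).\tag{5.1}$$

*Here $G$ is a smooth $\nu$-valued map with the following properties.*

(a) *$G^N=0$ whenever $w=0$ and $\nabla w=0$.*

(b) *The equation $G^E(z,0,(u,0),(\nabla u,0))=0$ says that the graph of $u$ is $J$-holomorphic.*

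(c) *There is a conformal identification $E|_\Sigma\cong\Lambda^{0,1}\otimes N$ for which the linearisation of $G$ in $\xi$, at $s=0$ and $\xi=0$, is*

$$G'(u,w)=(L^*w+B_1w,\ Lu+B_2w),\qquad L=\nabla^{0,1}+B_0.$$

*Here the $B_i$ are real-linear bundle maps, and $L^*$ is the formal adjoint for the metrics induced by $g$.*

*Proof.* The data $(z,s,\xi,\nabla\xi)$ determine the tangent plane to the slice of the graph at height $s$. Let $e_1,e_2$ be an oriented orthonormal basis of it. The unique associative plane containing it is spanned by $e_1$, $e_2$ and $e_1\times e_2$. This plane is close to $\mathbb R\partial_s\oplus T_z\Sigma$, so it contains a unique vector $\partial_s+G$ with $G\in\nu_z$. This defines $G$ and proves (5.1).

If $w=0$ and $\nabla w=0$, then $e_1,e_2$ are tangent to $C_s$. By (3.1), $e_1\times e_2\in\mathbb R\partial_s\oplus E$, which gives (a). If also $s=0$, then $G^E=0$ exactly when $e_1\times e_2=n$, that is, when $e_2=Je_1$. This gives (b).

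Differentiating $e_1\times e_2$ shows that the principal part of $G'$ is

$$|v|\,(e_1\times\nabla_{e_2}\xi-e_2\times\nabla_{e_1}\xi).$$

The maps $e_i\times$ are skew-adjoint complex structures on $\nu$. They send $N$ to $E$, because $e_i\times u$ is normal to $C$ and $g(e_i\times u,n)=g(Je_i,u)=0$. Hence they interchange $N$ and $E$. So the principal part is off-diagonal, and formally self-adjoint up to terms of order zero.

Its $N\to E$ part, viewed as a map $\operatorname{Hom}(T\Sigma,N)\to E$, vanishes on complex-linear maps by (b). It then sends an antilinear map $p$ to $-2|v|\,e_2\times p(e_1)$. This gives the conformal identification.

By (b), the $N\to E$ part of $G'$ is the normal Cauchy–Riemann operator $L$. By (a), the $N\to N$ part vanishes. This proves (c). ∎

### 5.2 A uniform linear estimate

Put $s=t\sigma$ and work on the fixed manifold $Q=[0,1]\times\Sigma$, so that $\partial_s=t^{-1}\partial_\sigma$. Let $\|\cdot\|_k$ be the ordinary $H^k$ norm on $Q$. Define

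$$\mathcal X_k=\{\xi\in H^{k+1}(Q;\nu):w|_{\partial Q}=0\},\qquad\mathbb D_L\xi=(\partial_su-L^*w,\ \partial_sw-Lu).$$

For $\xi\in\mathcal X_0$ and a section $b$ of $E$ independent of $\sigma$, we have

$$\|\mathbb D_L\xi-(0,b)\|_0^2=\|\partial_s\xi\|_0^2+\|L^*w\|_0^2+\|Lu+b\|_0^2.\tag{5.2}$$

Indeed, for smooth $\xi$ the cross terms add up to $-2\int_Q\partial_s\langle Lu+b,w\rangle=0$. The general case follows by density.

Let $\Pi\xi$ be the $L^2$ projection of $\int_0^1u\,d\sigma$ to $\ker L$. We identify $\operatorname{coker}L$ with $\ker L^*$.

**Lemma 5.2.** *For $k\ge0$ and $0<t\le1$, the equations*

$$\mathbb D_L\xi-(0,b)=f,\qquad\Pi\xi=a$$

*have a unique solution $(\xi,b)\in\mathcal X_k\oplus\ker L^*$ for each $(f,a)\in H^k\oplus\ker L$. It satisfies*

$$\|\xi\|_{k+1}+\|\partial_s\xi\|_k+t^{-1}\|w\|_k+|b|\le K_k(\|f\|_k+|a|),$$

*with $K_k$ independent of $t$.*

*Proof.* Choose orthonormal bases $\phi_i$ of $(\ker L)^\perp$ and $\phi_i'$ of $(\ker L^*)^\perp$ with $L\phi_i=\lambda_i\phi_i'$ and $L^*\phi_i'=\lambda_i\phi_i$, where $\lambda_i\ge c>0$. Write $f=(f^N,f^E)$. In the $i$-th mode the problem is

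$$\partial_su_i-\lambda_iw_i=f_i^N,\qquad\partial_sw_i-\lambda_iu_i=f_i^E,\qquad w_i|_{\sigma=0,1}=0.$$

By (5.2), this two-point boundary problem has no kernel, so it is uniquely solvable. The same identity gives $\lambda_i\|(u_i,w_i)\|_{L^2}\le\|f_i\|_{L^2}$.

On $\ker L$, we solve $\partial_su=f^N$ with mean $a$. On $\ker L^*$, we solve $\partial_sw=f^E+b$; the boundary conditions force $b=-\int_0^1f^E\,d\sigma$.

Sum the squared estimates with weights $(1+\lambda_i^2)^k$. This bounds $|b|$, and the norm of $\xi$ in $L^2([0,1];H^{k+1}(\Sigma))$, by $K(\|f\|_k+|a|)$. Now use the equation

$$\partial_\sigma\xi=t\big((L^*w,\ Lu+b)+f\big).$$

By induction on $l\le k+1$, it bounds $\partial_\sigma^l\xi$ in $L^2([0,1];H^{k+1-l}(\Sigma))$. This bounds $\|\xi\|_{k+1}$. The equation then bounds $\|\partial_s\xi\|_k$.

Finally, $w$ vanishes at $\sigma=0$, so $\|w\|_k\le K\|\partial_\sigma w\|_k\le Kt\|\partial_s\xi\|_k$. ∎

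### 5.3 The nonlinear problem

The usual Kuranishi model of $\Sigma$ consists of the small solutions $u_a\in\Gamma(N)$ and $\kappa_0(a)\in\ker L^*$ of

$$G^E(z,0,(u_a,0),(\nabla u_a,0))+\kappa_0(a)=0,\qquad\Pi u_a=a.$$

Here $u_a=a+O(|a|^2)$.

**Proposition 5.3.** *For small $t>0$ and $a$ in a fixed small ball $\mathcal B\subset\ker L$, there are a smooth section $\Xi=\Xi_{t,a}=(U,V)$ over $[0,t]\times\Sigma$ and an element $b=\kappa_t(a)\in\ker L^*$ such that*

$$\partial_s\Xi=G(z,s,\Xi,\nabla\Xi)+(0,b),\qquad V|_{s=0,t}=0,\qquad\Pi\Xi=a.\tag{5.3}$$

*They depend smoothly on $a$ and have the following properties.*

(a) *The differences $\Xi_{t,a}-(u_a,0)\in H^6(Q)$ and $\kappa_t(a)-\kappa_0(a)$ are $O(t)$, as is each of their derivatives in $a$.*

(b) *In the variables $(z,s)$, we have $\|\Xi\|_{C^1}+|b|\le K(t+|a|)$ and $\|\Xi\|_{C^3}\le K$.*

(c) *$\partial_sU=0$ at $s=0$ and at $s=t$.*

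(d) *The mean curvature vector $H$ of the graph $Y_{t,a}$ of $\Xi$ satisfies $|H|\le K|b|$.*

*Proof.* Take $k=5$ in Lemma 5.2. Because of the term $t^{-1}\|w\|_k$, the terms $B_1w$ and $B_2w$ are a perturbation of size $O(t)$. So for small $t$ the map

$$(\xi,b)\mapsto(\partial_s\xi-G'\xi-(0,b),\ \Pi\xi)$$

has an inverse $\mathcal R_t:H^5\oplus\ker L\to\mathcal X_5\oplus\ker L^*$, bounded uniformly in $t$.

Introduce an independent parameter $\tau$, and put

$$\mathcal N(\tau,\xi)=G(z,\tau\sigma,\xi,\nabla\xi)-G'\xi.$$

This is a smooth map from a neighbourhood of zero in $\mathbb R\times H^6(Q)$ to $H^5(Q)$. It does not depend on $t$, and both $\mathcal N$ and $d_\xi\mathcal N$ vanish at $(0,0)$.

By the contraction principle, the equation $(\xi,b)=\mathcal R_t(\mathcal N(\tau,\xi),a)$ has a unique solution in a fixed small ball, for all small $(\tau,a)$. The solution is smooth in $(\tau,a)$, with derivatives bounded uniformly in $t$. At $\tau=0$ it is $((u_a,0),\kappa_0(a))$, by Lemma 5.1(a) and uniqueness. Setting $\tau=t$ gives (5.3) and (a).

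The solution is smooth by elliptic regularity: the linearised boundary problem is a small perturbation of the elliptic one for $\mathbb D_L$.

Sobolev embedding on $Q$ bounds $\nabla^l\Xi$ pointwise by $K(t+|a|)$ for $l\le4$. Equation (5.3) expresses each $(z,s)$-derivative of order at most three in terms of these derivatives and $b$. This gives (b).

At $s=0,t$ we have $V=0$ and $\nabla V=0$. So (c) follows from Lemma 5.1(a).

For (d), consider the functional $\operatorname{vol}-\int\varphi$ on graphs. Its integrand is smooth and nonnegative, and vanishes where $\mathcal F:=\partial_s\xi-G$ vanishes. By Taylor's theorem, it is a quadratic form in $\mathcal F$ whose coefficients are smooth functions of the 1-jet of $\xi$. By (b), its Euler–Lagrange expression at $\Xi$ is therefore bounded by $K\|\mathcal F\|_{C^1}\le K|b|$. Since $d\varphi=0$, this is also the Euler–Lagrange expression of the volume. ∎

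By Lemma 5.1, $Y_{t,a}$ is associative exactly when $\kappa_t(a)=0$. This proves the first paragraph of Theorem 3. When $L$ is onto, it recovers the existence theorem of [LWZ].

## 6. Regularity and uniqueness

We now prove assertions 1 and 2 of Theorem 3. Let $A_j$ converge to $m\Sigma$, where either $m=1$ or $\Sigma$ is $m$-rigid. We drop the index $j$, and all limits are as $j\to\infty$.

### Step 1. The comparison graph

By the constancy theorem, the projection $(s,z)$ pushes $A$ forward to a multiple of $[0,t]\times\Sigma$. The multiple is $m$, because $\partial^-A\to m\Sigma$.

In the rigid case, put $a=0$. If $m=1$, define $a\in\ker L$ by

$$\langle a,\zeta\rangle_{L^2}=t^{-1}A\big(\langle u,\zeta\rangle\,ds\wedge\mathrm{vol}_\Sigma\big)\qquad(\zeta\in\ker L).$$

Hausdorff convergence gives $a\to0$. Let $\Xi$, $b$ and $Y=Y_{t,a}$ be given by Proposition 5.3. In the rigid case $b=0$. Put

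$$\xi'=(u',w')=\xi-\Xi(z,s),\qquad\delta=\max_{\operatorname{spt}A}|\xi'|+|b|.$$

Then $\delta\to0$. Extend $\Xi$ smoothly past $s=0$ and $s=t$ in any way; all estimates take place in $0\le s\le t$. Since $\Pi\Xi=a$, we have

$$A\big(\langle u',\zeta\rangle\,ds\wedge\mathrm{vol}_\Sigma\big)=0\qquad(\zeta\in\ker L).\tag{6.1}$$

If $\delta=0$, then $b=0$ and $\operatorname{spt}A\subset Y$. The constancy theorem then gives $A=mY$, as required.

So suppose that $\delta>0$ along a subsequence. We may assume that $b/\delta\to\beta\in\ker L^*$. We will derive a contradiction.

### Step 2. Tilt estimates

Let $D$ denote covariant differentiation on the pullback of $\nu$ to $M$. For a 3-plane $P$, put

$$\theta=\big|D\xi'|_P\big|,\qquad\theta_E=\big|Dw'|_P\big|.$$

The number $\theta$ is uniformly comparable to the distance between the unoriented planes $P$ and $\ker D\xi'$.

By Proposition 5.3(b), $\operatorname{tr}_PDD\xi'$ is a uniformly Lipschitz function of the point and the plane. At a point of $Y$, with $P=TY$, it equals $-D\xi'(H)$, because $\xi'$ vanishes on $Y$. Proposition 5.3(d) therefore gives $|\operatorname{tr}_PDD\xi'|\le K(\delta+\theta)$ on $\operatorname{spt}A$. Hence

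$$\Delta_P\tfrac12|\xi'|^2\ge\tfrac12\theta^2-K\delta^2,\qquad\Delta_P\tfrac12|w'|^2\ge\theta_E^2-K|w'|(\delta+\theta).\tag{6.2}$$

Both functions are Neumann. For $|w'|^2$, this holds because $w'=0$ on $C_0\cup C_t$. For $|u'|^2$, it follows from (3.1) and Proposition 5.3(c).

Write $\|\cdot\|$ for the $L^2(\mu)$ norm, and recall that $\mathbf M(A)\le Kt$. Integrating (6.2) gives

$$\|\theta\|^2\le K\delta^2t,\qquad\|\theta_E\|^2\le K\delta t^{1/2}\|w'\|.$$

Next apply Lemma 3.1(a) to $|w'|^2\nabla\rho$, with $\rho$ as in Lemma 3.2. On $\operatorname{spt}A$ we have $\Delta\rho\ge c$ and $|\nabla\rho|\le Kt$. This gives the Poincaré inequality $\|w'\|\le Kt\|\theta_E\|$. Altogether,

$$\int\theta^2\,d\mu\le K\delta^2t,\qquad\int(\theta_E^2+|w'|^2)\,d\mu\le K\delta^2t^3.\tag{6.3}$$

### Step 3. The magnified slices have a holomorphic limit

The connection splits the tangent bundle of the total space of $N$ as $T\Sigma\oplus N$. At $(z,\hat u)\in N$, let $\mathcal H$ be the graph of the antilinear map

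$$\beta(z)-B_0\hat u:T_z\Sigma\to N_z.$$

Using $\mathcal H\cong T\Sigma$, give $\mathcal H\oplus N$ the direct sum complex structure $\hat J$, metric, and Hermitian form $\hat\omega$. The projection $N\to\Sigma$ is holomorphic. A local section $\hat u$ has $\hat J$-holomorphic graph exactly when $L\hat u=\beta$.

The map $\Phi=(z,u'/\delta)$ sends $\operatorname{spt}A$ into the closed unit disc bundle of $N$. Put

$$\hat q=\Phi_*(P\llcorner ds),\qquad\mathfrak d=|\hat q|-\hat\omega(\hat q)\ge0.$$

Since $|\hat q|\le K(1+\theta/\delta)^2$, the first estimate in (6.3) gives $\int|\hat q|\,d\mu\le Kt$. We claim that

$$\int\mathfrak d\,d\mu=o(t).\tag{6.4}$$

Fix a small $\eta>0$. We divide the tangent planes into three sets, using a number $\eta'>0$ chosen in (ii).

**(i) Planes with $\theta\le\eta$.** For large $j$, such a plane is the graph of a linear map $(p_s,p):\mathbb R\oplus T_z\Sigma\to\nu_z$. It has the graph orientation, since it is calibrated, and it satisfies $p_s=G(z,s,\xi,p)$.

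Put $p'=p-\nabla\Xi$ and $p_s'=p_s-\partial_s\Xi$. These are $O(\theta)$, and their $E$-components are $O(\theta_E)$. Subtract (5.3) and expand $G^E$. Its arguments other than $z$ are all within $K\eta+o(1)$ of zero, so Lemma 5.1(c) gives

$$(p_s')^E=(p'^N)^{0,1}+B_0u'+B_2w'-b+O\big((\eta+o(1))(\delta+\theta)\big).$$

The bivector $\hat q$ is a bounded positive multiple of $(e_1+\ell e_1)\wedge(e_2+\ell e_2)$. Here $e_1,e_2$ is an oriented orthonormal basis of $\mathcal H$, and

$$\ell=(p'^N+B_0u')/\delta-\beta.$$

The norm of this wedge product is at most $1+\frac12|\ell|^2$. The value of $\hat\omega$ on it is $1+\frac12(|\ell^{1,0}|^2-|\ell^{0,1}|^2)$. Therefore

$$\mathfrak d\le K|\ell^{0,1}|^2\le K\delta^{-2}(\theta_E^2+|w'|^2)+(K\eta^2+o(1))(1+\theta^2/\delta^2).$$

By (6.3), these planes contribute at most $(K\eta^2+o(1))\,t$ to (6.4).

**(ii) Planes with $\theta>\eta$ and $\theta_E\le\eta'$.** We can choose $\eta'$ so that, for large $j$, the map $Du'$ sends $P\llcorner ds$ to a positively oriented bivector of $N_z$ for all such planes.

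Suppose this were impossible. Since $\Xi\to0$ in $C^1$, a sequence of offending planes would converge to an associative plane in $TW$, based at a point of $\Sigma$, with $\big|Du|_P\big|\ge\eta$. By (L2), this plane is $n\wedge e\wedge Je$. At a point of $\Sigma$, the map $Du$ kills $n$ and is the complex-linear projection $TC\to N$. So $Du(e)\ne0$, and $Du(e)\wedge Du(Je)$ is strictly positive. This is a contradiction.

For these planes, the purely vertical part of $\hat q$ is thus positive, and the remaining part is $O(\delta^{-1})$. Hence

$$\mathfrak d\le K\delta^{-1}\le K\theta^2/(\eta^2\delta).$$

By (6.3), they contribute at most $K\delta t/\eta^2=o(t)$.

**(iii) The remaining planes.** These have $\theta_E>\eta'$, so $\mathfrak d\le K\delta^{-2}\le K\theta_E^2/(\eta'\delta)^2$. By (6.3), they contribute at most $Kt^3/\eta'^2=o(t)$.

Letting $j\to\infty$ and then $\eta\to0$ proves (6.4).

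For almost every $\tau\in(0,t)$, the current $T_\tau=\Phi_\#\langle A,s,\tau\rangle$ is an integral cycle in the unit disc bundle. As in (4.2), the average over $\tau$ of $\mathbf M(T_\tau)$ is bounded, and the average of $\mathbf M(T_\tau)-T_\tau(\hat\omega)$ tends to zero.

Choose slices for which the first quantity is bounded and the second tends to zero. A subsequence converges to a compactly supported integral cycle $T$ with $\mathbf M(T)=T(\hat\omega)$. By (Q1), $T$ is a $\hat J$-cycle.

### Step 4. The limit lies in the zero section

Let $f$ be a smooth function on $N$, and put $\gamma=f\,\mathrm{vol}_\Sigma$. Then $|\Phi^*d\gamma(P)|\le K(1+\theta/\delta)$. Stokes' theorem and (6.3) give $|T_\tau(\gamma)-T_{\tau'}(\gamma)|\le Kt$ for almost all $\tau,\tau'$. Averaging over $\tau'$, we obtain

$$T(f\,\mathrm{vol}_\Sigma)=\lim t^{-1}A\big((f\circ\Phi)\,ds\wedge\mathrm{vol}_\Sigma\big).\tag{6.5}$$

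In particular, $T$ has degree $m$ over $\Sigma$.

The fibres of $N$ contain no closed holomorphic curves. So the normalisation of each component of $T$ gives a branched cover $\varpi:\Sigma'\to\Sigma$ of degree at most $m$, together with a section $\hat u$ of $\varpi^*N$ satisfying $(\varpi^*L)\hat u=\varpi^*\beta$.

In the rigid case we have $\beta=0$, and rigidity gives $\hat u=0$.

If $m=1$, then $T$ is the graph of a single section with $L\hat u=\beta$. Since $\beta\in\ker L^*$ is orthogonal to the image of $L$, we get $\beta=0$ and $\hat u\in\ker L$. By (6.1) and (6.5), $\hat u$ is also orthogonal to $\ker L$. So $\hat u=0$.

In both cases, $\beta=0$ and $T$ is supported on the zero section.

### Step 5. The contradiction

The tangent planes of $A$ satisfy $(ds\wedge\mathrm{vol}_\Sigma)(P)\ge c-K\theta^2$. Indeed, when $\theta$ is below a fixed small number, $P$ is a positively oriented graph of small slope. Otherwise the inequality holds for large $K$.

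Apply (6.5) with $f=|\hat u|^2$, and use (6.3). This gives

$$c\int|u'|^2\,d\mu\le A\big(|u'|^2\,ds\wedge\mathrm{vol}_\Sigma\big)+K\delta^2\int\theta^2\,d\mu=o(\delta^2t).$$

By (6.3), we also have $\int|w'|^2\,d\mu=o(\delta^2t)$.

By (6.2), Lemma 3.3 now applies to $|\xi'|^2/\delta^2$. It gives $\max_{\operatorname{spt}A}|\xi'|=o(\delta)$. Since $\beta=0$, we also have $|b|=o(\delta)$. This contradicts the definition of $\delta$, and proves Theorem 3. ∎

## 7. Proof of Theorem 1

### 7.1 The bijection

Let $\Sigma$ be a component of a $J$-cycle of class $\alpha$ through $\mathbf p$. Its operator $L$ is onto, so every $Y_{t,a}$ is associative. The graph $Y_{t,a}$ contains $\mathbf p\cap\Sigma$ exactly when

$$\operatorname{ev}_t(a):=\big(U_{t,a}(p,0)\big)_{p\in\mathbf p\cap\Sigma}=0.$$

By Proposition 5.3(a), $\operatorname{ev}_t$ is $O(t)$-close in $C^1$ to the map $a\mapsto(u_a(p))_p$. The derivative of the latter at zero is the evaluation isomorphism. So $\operatorname{ev}_t$ has a unique zero $a(t)$ in a fixed small ball, and $a(t)=O(t)$. Put $Y_t(\Sigma)=Y_{t,a(t)}$.

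For small $t$, the assignment

$$\sum m_i\Sigma_i\longmapsto\sum m_iY_t(\Sigma_i)$$

is an injection from the finite set of cycles into $\mathcal M_t(\alpha)$. The components of each image are disjoint, because the $\Sigma_i$ are disjoint.

Suppose that the map is not onto for some sequence $t_j\to0$. Choose $A_j\in\mathcal M_{t_j}(\alpha)$ outside its image. By Theorem 2, a subsequence converges to a $J$-cycle $S=\sum m_i\Sigma_i$ of class $\alpha$. By Hausdorff convergence, $S$ passes through $\mathbf p$.

For large $j$, the current $A_j$ splits into instantons supported in disjoint neighbourhoods of the $\Sigma_i$. The $i$-th piece converges to $m_i\Sigma_i$. By Theorem 3, it equals $m_iY_{t_j,a_j}$ with $a_j\to0$. It contains $\mathbf p\cap\Sigma_i$, so $a_j=a(t_j)$. Thus $A_j$ is in the image, a contradiction.

### 7.2 The weights

Let $Y=Y_t(\Sigma)$. Linearising (5.1) at $Y$ gives its deformation operator $D_Y:\mathcal X_0\to L^2$. Up to bundle isomorphisms, this is the Dirac operator with coassociative boundary condition studied in [GW].

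The bundle $\nu=N\oplus(\Lambda^{0,1}\otimes N)$ has a complex structure that preserves the boundary condition. It commutes with the symbol of $D_Y$ up to $O(t)$. Let $D^r$, for $0\le r\le1$, be the straight path from $D_Y$ to its complex-linear part. We show below that this path consists of Fredholm operators, so it orients $\det D_Y$.

Define the sign of $Y$ to be the sign of the evaluation map $\ker D_Y\to\bigoplus_{p\in\mathbf p\cap\Sigma}N_p$. If $Y\cong[0,1]\times T^2$ occurs with multiplicity $m>1$, define three further signs by twisting $D_Y$ with the nontrivial flat real line bundles on $Y$. Define $\operatorname{wt}(Y,m)$ from these signs by the rule in Section 2, and put

$$\operatorname{wt}\Big(\sum m_iY_i\Big)=\prod\operatorname{wt}(Y_i,m_i).$$

**Lemma 7.1.** *For small $t$, these signs are defined and equal the corresponding signs of $\Sigma$. In particular, they do not depend on the coordinates used.*

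*Proof.* Give $\mathcal X_0$ the norm $\|\xi\|_*=\|\xi\|_1+\|\partial_s\xi\|_0$. Lemma 5.1(c), Proposition 5.3(b), and the inequality $\|w\|_0\le t\|\partial_sw\|_0$ give

$$\|(D_Y-\mathbb D_L)\xi\|_0\le Kt\|\xi\|_*.$$

Let $L^r$ be the straight path from $L$ to its complex-linear part. Taking complex-linear parts commutes with taking adjoints. So $D^r-\mathbb D_{L^r}$ satisfies the same bound.

Choose a finite-dimensional complex subspace $\mathcal V\subset\Gamma(E|_\Sigma)$ such that $(u,b)\mapsto L^ru+b$, with $b\in\mathcal V$, is onto for every $r$. Let $\mathcal K^r$ be the kernel of this map. Consider the operator

$$\mathcal X_0\oplus\mathcal V\to L^2,\qquad(\xi,b)\mapsto\mathbb D_{L^r}\xi-(0,b).\tag{7.1}$$

Its image contains every section $(0,b')$ independent of $\sigma$. So it is onto, by Lemma 5.2 applied to $L^r$. By (5.2), its kernel is $\mathcal K^r$, regarded as a space of sections independent of $\sigma$.

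On the $L^2$-orthogonal complement of this kernel, (7.1) is bounded below uniformly in $r$ and $t$. To see this, split $u$ into its $\sigma$-mean and the remainder. Then use (5.2), the Poincaré inequality in $\sigma$, and the elliptic estimates on $\Sigma$.

It follows that, for small $t$, the operator $(\xi,b)\mapsto D^r\xi-(0,b)$ is also onto, and its kernel is the graph of a map of norm $O(t)$ over $\mathcal K^r$. In particular, $D^r$ is Fredholm. Orthogonal projection identifies the two kernels continuously in $r$, and complex-linearly at $r=1$. So it preserves their orientations at $r=0$.

At $r=0$, the operator $L$ is onto. The same argument without $\mathcal V$ shows that $D_Y$ is onto and that $\ker D_Y$ is $O(t)$-close to $\ker L$. The two kernels above are then extensions of $\mathcal V$ by $\ker D_Y$ and by $\ker L$, and their identification respects these extensions up to $O(t)$. Hence $\Pi:\ker D_Y\to\ker L$ is an orientation-preserving isomorphism.

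Its inverse is $\partial_a\Xi_{t,a}$ at $a=a(t)$. So evaluation on $\ker D_Y$ corresponds to $d\operatorname{ev}_t$, which is $O(t)$-close to evaluation on $\ker L$. The two signs therefore agree.

The linear estimates are unchanged by twisting with a flat real line bundle. For a multiple torus, the twisted operators on $\Sigma$ are invertible. The same argument shows that those on $Y$ are invertible and have the same signs. ∎

The bijection of Section 7.1 thus preserves weights. Theorem 1 now follows from (Q2). ∎

## 8. Proof of Theorem 4

**Part 1.** The pair $(\omega,J)$ depends continuously on $\varphi$, so openness follows from (Q2). For density, it suffices to realise each $\omega$-compatible $J'$ near $J$ by a small exact perturbation of $\varphi$.

The map $\vartheta(w)=\iota_w\varphi|_C$ identifies $E$ with the bundle of $J$-anti-invariant 2-forms. Let $\vartheta'(w)$ be the $J'$-anti-invariant part of $\vartheta(w)$. Choose a cutoff $\chi$ supported in $\mathcal U$ and equal to $1$ near $C$. Define

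$$\gamma_{(x,s,w)}=\chi\,\pi^*\big(\vartheta'(w)-\vartheta(w)\big),\qquad\varphi'=\varphi+d\gamma.$$

As $J'\to J$, we have $\varphi'\to\varphi$ smoothly. So $\varphi'$ is a closed $G_2$-structure.

The form $\gamma$ vanishes along $W$, so $\varphi'$ and $\varphi$ have the same pullback to $W$. Hence the $C_t$ remain coassociative, and $\omega$ is unchanged.

For $w\in E$, we have $\iota_w\varphi'|_C=\vartheta'(w)$. So the new bundle of self-dual forms on $C$ is $\mathbb R\omega\oplus\vartheta'(E)$, which is the bundle of self-dual forms of $\omega(\cdot,J'\cdot)$. This bundle determines the conformal class. The induced almost complex structure is therefore $J'$.

**Part 2.** By (Q2), choose $J$ that is regular for all the given classes. Approximate $\omega(\cdot,J\cdot)$ smoothly by a real-analytic metric $g'$. Let $\omega'$ be the projection of $\omega$ to the $g'$-harmonic self-dual forms. It is close to $\omega$, so it is symplectic. By openness, the almost complex structure determined by $(g',\omega')$ is still regular for the given classes.

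Bryant [Br] proved that every closed oriented real-analytic Riemannian 4-manifold with trivial $\Lambda^+$ embeds isometrically as a coassociative in a torsion-free $G_2$-manifold. Apply this to $(C,g')$. By McLean's theorem [Mc], every harmonic self-dual form is the velocity of a family of coassociatives. The family with velocity $\omega'$ has the required properties. ∎

## 9. Proof of Theorem 5

Lemma 3.1 does not use disjointness. Put $\rho_0=\operatorname{dist}(\cdot,C)^2$. By (L1), $\Delta\rho_0\ge c$ near $C$. Also $\rho_0\le K_1t^2$ on $C_0\cup C_t$. As in Lemma 3.2, interior monotonicity and the maximum principle give $\rho_0\le K_1t^2$ on $\operatorname{spt}A$.

Fix an open set $\Omega\Subset C\setminus Z$. The coordinates $(x,s,w)$ of Section 3 exist over a slightly larger open set. Choose a cutoff $\chi(x)\ge0$ supported in that set and equal to $1$ on $\Omega$.

For large $K_2$, the function $F=\chi|w|+K_2\rho_0$ has $\Delta F>0$ on $\{\chi|w|>0\}$. This set misses $C_0\cup C_t$. The maximum principle, with $\lambda=2K_1K_2t^2$, gives $\chi|w|\le Kt^2$ on $\operatorname{spt}A$. Testing with $\nabla|\chi w|^2$ then gives

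$$\int\big|D(\chi w)|_P\big|^2\,d\mu\le Kt^2\,\mathbf M(A).$$

Therefore (4.3) holds over $\Omega$.

For almost every $\tau$, the projected slice $S_\tau$ is a locally integral cycle in $\Omega$. It vanishes unless $|\tau|\le Kt$, and (4.2) holds with integration over this range. Slices with $\tau\notin[0,t]$ are boundaries in $\Omega$ of currents of mass $O(t)$. Slices with $\tau\in(0,t)$ differ from each other by such boundaries.

As in Section 4, we can choose $\tau_j\in(0,t_j)$ so that a subsequence of the $S_{\tau_j}$ converges in $\Omega$ to a locally integral cycle $S$ calibrated by $\omega$. For $f\in C_c^\infty(\Omega)$, we then have

$$t_j^{-1}\int\pi^*f\,d\mu_j=t_j^{-1}\int S_\tau(f\omega)\,d\tau+o(1)\longrightarrow S(f\omega).$$

A calibrated integral cycle is determined by its area measure. So an exhaustion of $C\setminus Z$ and a diagonal argument give a single cycle on $C\setminus Z$. Its area is at most $\Lambda$, by the mass bound. ∎
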